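\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\M}{\mathbf M}
\newcommand{\eps}{\epsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cart}{\mathrm{cart}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}

\title{On the relaxation of polyconvex functionals with linear growth in arbitrary dimension: all obstructions are two-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which Cartesian currents in $\Om\times\R^m$, $\Om\subset\R^n$, are limits of smooth graphs, for arbitrary $n$ and $m$. We prove that approximability with bounded area, and approximability with convergence of the area, are both decided by the restrictions of the current to the $2$-skeleta of generic grids. Under strict convergence in $BV$ they are decided by the two-dimensional slices. This reduces the description of the domain of the relaxed area to two-dimensional conditions. We also compute the relaxation in $W^{1,p}$, $p\ge2$, of polyconvex functionals with linear growth at every Sobolev map. The singular term is the value of a Plateau problem for vertical currents, and the formula fails for all $p<2$. In particular we obtain a formula for the total variation of the Jacobian in dimension $n\ge3$.
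\end{abstract}

\noindent{\bf AMS (MOS) 2020 Subject Classification:} 49J45, 49Q15, 49Q05, 28A75.

\section{Introduction}

Let $n,m\ge2$ and let $\Om\subset\R^n$ be a bounded Lipschitz open set. The graph of a smooth map $u:\Om\to\R^m$ has area
\[
\mathbb A(u,\Om)=\int_\Om|\mathcal M(\nabla u)|\,dx,
\]
where $\mathcal M(\nabla u)$ collects all the minors of $\nabla u$, the one of order zero being $1$. This is the model for the polyconvex energies $\int_\Om g(\mathcal M(\nabla u))\,dx$ with $g$ convex and of linear growth. Following \cite{DG,ADM}, one extends it to nonsmooth maps by taking the least limit of the areas of $C^1$ approximations. We write $\mathcal A^{L^1}(u,\Om)$ when these converge in $L^1$, and $\mathcal A(u,\Om)$ when they converge strictly in $BV$. The basic questions are when these quantities are finite and what their value is.

The functional $\mathcal A^{L^1}$ is nonlocal \cite{ADM}, and it is hard to compute even for the planar vortex \cite{BES}. Scala \cite{Sc} proved that $\mathcal A(u,\cdot)$ is a measure if $n=2$, whereas this fails for $n=m=3$ \cite{CM}. Explicit formulas are known for special classes of maps, such as circle-valued maps and planar piecewise Lipschitz maps \cite{BCS,BCS2,CM}. Mucci and Scala \cite{MS} recently extended them to general integrands, when $m=2$ and $\mathcal A(u,\Om)$ is the mass of the limit of the approximating graphs.

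Such limits are Cartesian currents \cite{GMS}: integer rectifiable cycles $T=G_u+S$ made of the graph of a $BV$ map and a vertical part. Let $\cart$ denote the class of those with bounded support. We write $u_j\to T$ if the $u_j$ are uniformly bounded and $G_{u_j}\wto T$, and we set
\[
\mathcal A^{L^1}(T):=\inf\{\liminf_j\mathbb A(u_j,\Om):u_j\in C^1(\Om;\R^m),\ u_j\to T\}.
\]
We define $\mathcal A(T)$ by requiring in addition that $u_j\to u$ strictly. For bounded $u$, truncation and compactness give
\begin{equation}\label{minT}
\mathcal A^{L^1}(u,\Om)=\min_T\mathcal A^{L^1}(T),\qquad \mathcal A(u,\Om)=\min_T\mathcal A(T),
\end{equation}
where $T\in\cart$ has underlying map $u$ and $\min\varnothing=+\infty$.

This leads to the approximation problem of Giaquinta, Modica and Sou\v cek: when is $\mathcal A^{L^1}(T)$ finite, and when does it equal the mass $\M(T)$? Neither property is automatic \cite{Ma,GMS93,Mu98}. The obstruction in these examples is that a loop may bound a current of zero mass without bounding a disc of small area, as the double eight curve does (see \cite[Section 6]{Sc}). The closest earlier result is due to Mucci \cite{Mu01}. He showed that a graph \emph{without vertical part} can be approximated in area if and only if its restrictions to almost all $2$-planes can. We treat arbitrary Cartesian currents, and both questions.

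For $h>0$ and $a\in[0,1]^n$, let $K=K(h,a)$ be the complex of the closed cubes of the lattice $h(a+\mathbb Z^n)$ contained in $\Om$, and let $K^k$ be its $k$-skeleton. For a.e.\ $a$, the current $T$ has a slice $T_F$ over every face $F$. Put
\begin{align*}
\M_2(T,K)&:=\sum_{k=1}^2h^{n-k}\sum_{\dim F=k}\M(T_F),\\
\mathcal A_2(T,K)&:=\inf\,\liminf_j\sum_{k=1}^2h^{n-k}\sum_{\dim F=k}\mathbb A(w_j,F).
\end{align*}
The infimum is over sequences of Lipschitz maps $w_j:K^2\to\R^m$ such that $w_j|_F\to T_F$ whenever $\dim F\le2$. Using the upper integral, we set
\[
\mathcal A_2(T):=\liminf_{h\to0}\int^*_{[0,1]^n}\mathcal A_2(T,K(h,a))\,da .
\]
Below, $X\simeq Y$ means $C^{-1}X\le Y\le CX$ with $C=C(n,m)$, infinite values being allowed.

\begin{theorem}\label{T1}
Let $T\in\cart$. Then:
\begin{itemize}
\item[(i)] $\mathcal A^{L^1}(T)\simeq\M(T)+\mathcal A_2(T)$;
\item[(ii)] $\mathcal A^{L^1}(T)=\M(T)$ if and only if $\mathcal A_2(T,K(h,a))=\M_2(T,K(h,a))$ for every $h$ and a.e.\ $a$.
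\end{itemize}
\end{theorem}

By \eqref{minT}, a bounded map has finite $L^1$-relaxed area exactly when it underlies a current $T\in\cart$ with $\mathcal A_2(T)<\infty$. Under strict convergence the planes can be examined one at a time. In the next statement $P$ ranges over all translates of the coordinate $2$-planes, and $T_P$ is the slice of $T$ over $P$.

\begin{theorem}\label{T2}
Let $\Om$ be convex and let $T\in\cart$. Then:
\begin{itemize}
\item[(i)] $\mathcal A(T)\simeq\M(T)+\int\mathcal A(T_P)\,dP$;
\item[(ii)] $\mathcal A(T)=\M(T)$ if and only if $\mathcal A(T_P)=\M(T_P)$ for a.e.\ $P$;
\item[(iii)] for every bounded $u\in BV(\Om;\R^2)$ we have $\mathcal A(u,\Om)\simeq\int\mathcal A(u|_P,P\cap\Om)\,dP$.
\end{itemize}
\end{theorem}

In $W^{1,p}$ with $p\ge2$ the two-dimensional obstruction is absent, and we obtain an exact formula for every map. We say that a current has \emph{order greater than $p$} if it vanishes on the forms with at most $p$ vertical differentials. Let $\mathscr S_p(u)$ be the set of integer rectifiable $n$-currents $S$ in $\Om\times\R^m$ of finite mass and order greater than $p$ such that $\partial S=-\partial G_u$. By convention it is empty if $\mathcal M(\nabla u)\notin L^1$. Let $g$ be convex, with recession function $g^\infty$, and assume that for some $c,C>0$
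\begin{equation}\label{growth}
c\sum_{k>p}|\xi_{(k)}|\le g(\xi)\le C|\xi| ,
\end{equation}
where $\xi_{(k)}$ collects the components corresponding to minors of order $k$. Define
\[
\mathcal F_p(u):=\inf\Big\{\liminf_j\int_\Om g(\mathcal M(\nabla u_j))\,dx:\ u_j\in C^1(\Om;\R^m),\ u_j\to u\text{ in }W^{1,p}\Big\}.
\]

\begin{theorem}\label{T3}
Let $2\le p<\infty$ and $u\in W^{1,p}(\Om;\R^m)$. For every $S\in\mathscr S_p(u)$ there are $u_j\in C^\infty(\overline\Om;\R^m)$ such that
\[
u_j\to u\text{ in }W^{1,p},\qquad G_{u_j}\wto G_u+S,\qquad \mathbb A(u_j,\Om)\to\M(G_u+S).
\]
Moreover
\begin{equation}\label{formula}
\mathcal F_p(u)=\int_\Om g(\mathcal M(\nabla u))\,dx+\min_{S\in\mathscr S_p(u)}\int g^\infty(\vec S)\,d\|S\| .
\end{equation}
If $p$ is not an integer, the relaxation under weak convergence in $W^{1,p}$ is also given by \eqref{formula}.
\end{theorem}

The last assertion belongs to the theory of relaxation below the growth exponent \cite{Mar,BFM}. For $g=|\det|$ it identifies, when $n\ge3$, the total variation of the Jacobian studied by Fonseca, Fusco and Marcellini \cite{FFM}. This had been computed for special classes of maps \cite{FFM,Pa,DP}. The threshold $p=2$ is sharp. We point out that Theorems \ref{T1} and \ref{T2} do not give the exact value of the gap between relaxed area and mass when this gap is positive.

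The proof has a topological part and a metric part. First we extend the data from the $2$-skeleton, one dimension at a time. By the Hurewicz theorem, on cells of dimension at least three a current can be replaced by a map of almost the same volume. This observation is due to White \cite{Wh}, and the strategy of working on skeleta is that of \cite{Mu01} and of the theory of Sobolev maps into manifolds \cite{Be,HL}. Concentrating the extension near the dual skeleton gives ``staircase'' graphs. These have the right mass in each coordinate direction, but their Euclidean area is too large.

The main difficulty is to remove this excess while keeping a graph, since many vertical sheets with different directions may lie over the same region of $\Om$. We first deform the target, so that only finitely many level sets carry the vertical mass. We then flatten these level sets by a homeomorphism of $\Om$. Finally we apply an oblique projection inside each fibre.

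Section \ref{sec2} fixes the notation, and Section \ref{sec3} contains the tools. The approximating sequences are built in Section \ref{sec4}, and the three theorems are proved in Section \ref{sec5}. Section \ref{sec6} gives representation formulas and the counterexample for $p<2$.

\section{Notation and Setting}\label{sec2}

\subsection{Notation}
We put $U:=\Om\times\R^m$. The letter $C$ denotes constants depending only on $n,m,p$, unless otherwise stated. For a linear map $L$, $\Lambda^kL$ is the induced map on $k$-vectors.

\medskip\noindent\textbf{Components.}
Let $(e_i)$ and $(\varepsilon_l)$ be the canonical bases of $\R^n$ and $\R^m$. For multi-indices with $|\alpha|=|\beta|$, $M^\beta_\alpha$ is the minor with columns $\alpha$ and rows $\beta$. We write an $n$-vector of $\R^{n+m}$ as
\[
\xi=\sum_\beta\xi^\beta\wedge\varepsilon_\beta,\qquad \xi^\beta=\sum_{|\alpha|=|\beta|}\pm\,\xi^\beta_\alpha\,e_{\bar\alpha},
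\]
where $\bar\alpha$ is the complement of $\alpha$. The signs are such that $\mathcal M(\nabla v)=\bigwedge_i(e_i+\partial_iv)$ has components $M_\alpha^\beta(\nabla v)$. The \emph{order} of a component is $|\beta|$, and $\xi_{(k)}$ is the part of order $k$. A current of finite mass is the vector measure $T=\vec T\|T\|$, so $T^\beta_\alpha$, $T^\beta$ and $T_{(k)}$ are measures on $U$.

\medskip\noindent\textbf{Cartesian currents.}
We use the closure theorem of \cite[Vol.\ I, Section 4.2]{GMS}. It states that if $u_j\to u$ in $L^1$ and the $u_j$ are Lipschitz with bounded area, then a subsequence of the graphs converges to an integer rectifiable cycle $T=G_u+S$. Here $u\in BV$, $\mathcal M(\nabla u)\in L^1$ and $S_{(0)}=0$. We have $T_{(0)}=(\id\times u)_\sharp\mathcal L^n$, and $\|S\|$ is singular with respect to $T_{(0)}$.

At $\|T\|$-a.e.\ point the tangent plane can be written as
\begin{equation}\label{plane}
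\{(x,Ax+y):x\in H,\ y\in V\}.
\end{equation}
Here $V\subset\R^m$ and $H\subset\R^n$ are subspaces of dimensions $k$ and $n-k$, and $A:\R^n\to V^\perp$ is linear and vanishes on $H^\perp$. We call $k$ the order of the point. The components of $\vec T$ of order less than $k$ vanish there. The points of order zero carry $G_u$, and at these points $A=\nabla u$.

We often use Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}. If vector measures $\lambda_j\wto\lambda$ satisfy $|\lambda_j|(U)\to|\lambda|(U)$, then $\int f(z,\frac{\lambda_j}{|\lambda_j|})\,d|\lambda_j|\to\int f(z,\frac{\lambda}{|\lambda|})\,d|\lambda|$ for all bounded continuous $f$.

\medskip\noindent\textbf{Slices.}
We write $P\parallel\alpha$ for the planes $\{x_{\bar\alpha}=\mathrm{const}\}$, and likewise for faces. By the slicing theory of \cite[4.3]{Fe},
\begin{equation}\label{slice}
T^\beta_\alpha=\int_{P\parallel\alpha}(T_P)^\beta_\alpha\,dP,\qquad |T^\beta_\alpha|=\int_{P\parallel\alpha}|(T_P)^\beta_\alpha|\,dP,
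\end{equation}
and $\int_{P\parallel\alpha}\M(T_P)\,dP=\int|\vec T\res dx_{\bar\alpha}|\,d\|T\|$. For a.e.\ $a$ the slices $T_F$ are integral currents, and $\partial T_F$ is the signed sum of the slices over the faces of $\partial F$. We denote by $Y_F$ the projection of $T_F$ onto $\R^m$. For $F\parallel\alpha$ and $w:F\to\R^m$ Lipschitz we put
\[
\Vol^\beta(w,F):=\int_F|M^\beta_\alpha(\nabla w)|\,d\mathcal H^{|\alpha|}.
\]

\subsection{Relaxation and approximation}
The projection onto a cube of $\R^m$ is $1$-Lipschitz, so it increases neither area nor total variation. Hence, given $T\in\cart$, all competitors may be taken with values in one large cube $Q$.

An \emph{approximation} of $T$ is a sequence of Lipschitz maps $v_j:\Om_j\to\R^m$ with bounded area such that $v_j\to T$. Here the $\Om_j\subset\Om$ are open and eventually contain every compact subset of $\Om$. Passing to a subsequence and shrinking $\Om_j$, we always assume that
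\[
|(G_{v_j})^\beta_\alpha|\wto\mu^\beta_\alpha
\]
with convergence of the total masses. We put $\mu:=\sum\mu^\beta_\alpha$. Clearly $\mu^\beta_\alpha\ge|T^\beta_\alpha|$. The approximation is \emph{sharp at order $k$} if equality holds whenever $|\beta|=k$. It is always sharp at order zero. It is \emph{$p$-controlled} if in the same sense
\[
(\id\times v_j)_\sharp(|\nabla v_j|^p\mathcal L^n)\wto\sigma,\qquad\text{with $\sigma$ finite and }\sigma\ll T_{(0)} .
\]
In that case $\mu^\beta_\alpha\ll T_{(0)}$ for $|\beta|\le p$, because $|M^\beta_\alpha(\nabla v)|\le C(1+|\nabla v|^p)$.

\begin{lemma}\label{smooth}
Given an approximation $(v_j)$ of $T$, there are $u_j\in C^\infty(\overline\Om;\R^m)$ with $u_j\to T$ for which the upper limits of the area and of $\int|\nabla\cdot|^p$ (for a given $p\ge1$) do not exceed those for $(v_j)$.
\end{lemma}
\begin{proof}
Let $\theta_t=\id-tX$, with $X$ a smooth outward field transversal to $\partial\Om$. For small $t>0$ we have $\theta_t(\overline\Om)\subset\Om$, and $\theta_t\to\id$ in $C^1$. Mollify $v_j\circ\theta_t$ and take a diagonal sequence.
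\end{proof}

Diagonal arguments are legitimate here and below, since weak convergence is metrizable on sets of bounded mass.

\section{Tools and preliminary results}\label{sec3}

\subsection{Slices and grids}

\begin{lemma}\label{inherit}
Let $u_j\in C^1(\Om;\R^m)$ have bounded area and let $u_j\to T$. Along a subsequence the following hold for a.e.\ coordinate plane $P$ of any dimension, and for the faces $F$ of $K(h,a)$, for every $h$ and a.e.\ $a$.
\begin{itemize}
\item[(a)] $u_j|_P\to T_P$, and $G_{u_j|_F}\to T_F$ in the flat norm.
\item[(b)] If $\mathbb A(u_j,\Om)\to\M(T)$, then the areas over $P$ and $F$ converge to $\M(T_P)$ and $\M(T_F)$.
\item[(c)] If $u_j\to u$ strictly, then $u_j|_P\to u|_P$ strictly.
\end{itemize}
\end{lemma}
\begin{proof}
The graphs converge locally in the flat norm. Choosing a subsequence with summable flat distances gives (a), by \cite[4.2.1, 4.3.1]{Fe}.

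For (b), put $f_j(P)=\mathbb A(u_j,P\cap\Om)$ and $f(P)=\M(T_P)$. Then $\liminf f_j\ge f$ a.e., and $\int f_j\to\int f$ by Reshetnyak's theorem. Hence $f_j\to f$ in $L^1$, and a.e.\ along a subsequence. The convergence passes to the faces, since for a.e.\ $a$ the measure $\|T_P\|$ gives no mass to $\partial F\times\R^m$. The same argument with total variations gives (c); compare \cite[Lemma 3.12]{Sc}.
\end{proof}

For $f\in L^1(\R^d)$ we have
\begin{equation}\label{riemann}
h^d\sum_{z\in\mathbb Z^d}f(h(a+z))\longrightarrow\int_{\R^d}f\qquad\text{in }L^1([0,1]^d,da)\text{ as }h\to0.
\end{equation}
Indeed this is clear for $f\in C_c$, and the left-hand side has norm at most $\|f\|_{L^1}$. Apply \eqref{riemann} to \eqref{slice}, tested with countably many functions. We find that every sequence $h_i\to0$ has a subsequence such that, for a.e.\ $a$, the grids $K_i=K(h_i,a)$ satisfy
\begin{equation}\label{good}
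h_i^{n-k}\sum_{F\parallel\alpha}(T_F)^\beta_\alpha\wto T^\beta_\alpha,\qquad
\limsup_i h_i^{n-k}\sum_{F\parallel\alpha}|(T_F)^\beta_\alpha|(U)\le|T^\beta_\alpha|(U)
\end{equation}
whenever $|\alpha|=|\beta|=k$. We call such grids \emph{good}. We may also require the convergence of the Riemann sums of countably many further integrable functions of $P$.

\subsection{Filling cells of dimension at least three}
The next lemma is a form of White's theorem \cite{Wh}. We include a proof because we need to control the current as well as the volume.

\begin{lemma}\label{white}
Let $F$ be a cube of dimension $k\ge3$, let $w:\partial F\to Q$ be Lipschitz, and let $Y$ be an integral $k$-current in $Q$ with $\partial Y=w_\sharp\cur{\partial F}$. For every $\eta>0$ there is a Lipschitz extension $w$ to $F$, with values within distance $1$ of $Q$, such that $w_\sharp\cur F$ is $\eta$-close to $Y$ in the flat norm and
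\[
\Vol^\beta(w,F)\le|Y^\beta|(\R^m)+\eta\qquad\text{for all }|\beta|=k.
\]
\end{lemma}
\begin{proof}
Approximate $w$ uniformly by piecewise affine maps with bounded Lipschitz constants. The linear homotopy has arbitrarily small $k$-volume. Inserting it in a collar of $\partial F$ and adding it to $Y$, we may assume that $w$ is piecewise affine.

By \cite[4.2.21]{Fe} there is an integer polyhedral chain that is flat-close to $Y$ and has almost the same mass. Its boundary differs from $\partial Y$ by a polyhedral cycle which bounds a current of small mass. By the deformation theorem \cite[4.2.9]{Fe}, this cycle also bounds a polyhedral chain of small mass. So we find a polyhedral chain $Z$ with $\partial Z=\partial Y$, flat-close to $Y$ and of almost the same mass. By Reshetnyak's theorem, $|Z^\beta|(\R^m)$ is close to $|Y^\beta|(\R^m)$.

Take a triangulation $\Delta$ of a cube slightly larger than $Q$ such that $w(\partial F)\subset\Delta^{k-1}$ and $Z=\sum c_E\cur E$ is simplicial. For each $E$ choose $|c_E|$ small simplices inside $F$, all mutually disjoint. Map them affinely onto $E$, with the orientation given by the sign of $c_E$. Let $F'$ be the rest of $F$.

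Now $w$ maps $\partial F'$ into $\Delta^{k-1}$, and $w_\sharp\cur{\partial F'}=\partial Y-\partial Z=0$. The skeleton $\Delta^{k-1}$ is $(k-2)$-connected, and $k-1\ge2$. The only obstruction to extending $w$ to a map $F'\to\Delta^{k-1}$ lies in $\pi_{k-1}(\Delta^{k-1})$. By the Hurewicz theorem this group is $H_{k-1}(\Delta^{k-1})$, and the obstruction is the class of $w_\sharp\cur{\partial F'}$, which is zero. So the extension exists, and it can be taken piecewise affine. It has zero $k$-volume on $F'$. Hence $w_\sharp\cur F=Z$ and $\Vol^\beta(w,F)=|Z^\beta|(\R^m)$.
\end{proof}

\subsection{A concentrating map}\label{secR}
We use a regularized radial retraction onto a skeleton, as in the deformation theorem. Consider a cubical lattice of mesh $h$ in $\R^d$, an integer $0\le\ell<d$, and $\eps\in(0,1)$. For $x$ in the cube with centre $c$, put $s_i=2|x_i-c_i|/h$. Let $s_*$ be the $(\ell+1)$-th smallest of the $s_i$, and define
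\[
R_\eps(x)_i:=c_i+\frac h2\,\mathrm{sgn}(x_i-c_i)\,\min\Big\{1,\frac{s_i}{\max\{\eps,s_*\}}\Big\}.
\]
This map is Lipschitz, is smooth outside a closed null set, and maps every cell into itself. The following properties are read off the formula.
\begin{itemize}
\item[(R1)] The set $\{s_*>\eps\}$ is mapped into the $\ell$-skeleton. On $\{s_*<\eps\}$ the matrix $\nabla R_\eps$ is diagonal, with entries $\eps^{-1}1_{\{s_i<\eps\}}$. Hence for $k>\ell$ the map $\Lambda^k\nabla R_\eps$ is diagonal almost everywhere, with entries
\[
J^\beta_\eps:=\prod_{i\in\beta}\eps^{-1}1_{\{s_i<\eps\}},\qquad|\beta|=k .
\]
\item[(R2)] We have $|\nabla R_\eps|\le C/\max\{\eps,s_*\}$, and $\{s_*<t\}$ has relative measure at most $Ct^{\ell+1}$. Hence $s_*^{-q}$ has finite mean for $q<\ell+1$. Together with (R1), this shows that $W_\eps:=\sum_{k\ge0}|\Lambda^k\nabla R_\eps|$ has mean at most $C$.
\end{itemize}

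\subsection{Transformations near rectifiable sets}
We start from a covering fact. Let $\lambda$ be a finite measure on an open set $O\subset\R^d$, let $f$ be a bounded Borel map, and let $0<\eta<1/2$. Let $E$ be a Borel set such that $\lambda\res E$ is a finite sum of rectifiable measures, possibly of different dimensions.

Then there are finitely many disjoint closed balls $B_i=\overline B(z_i,(1+\eta)r_i)\subset O$, with $z_i\in E$ and $r_i<\eta$, with the following property. Let $D_i$ be the disc of centre $z_i$ and radius $r_i$ in the approximate tangent plane of $\lambda$ at $z_i$, and let $O_i=\{\dist(\cdot,D_i)<\eta^2r_i\}$. Then
\begin{equation}\label{cover}
\lambda\Big(E\setminus\bigcup_iB_i\Big)+\sum_i\Big(\lambda(B_i\setminus O_i)+\int_{O_i}|f-f(z_i)|\,d\lambda\Big)\le C\eta\,\lambda(O).
\end{equation}
Indeed, $\lambda$-a.e.\ point of $E$ is a Lebesgue point of $f$ at which $\lambda$ blows up to a flat measure. For all small balls centred at such a point, the term in the sum is at most $C\eta\lambda(B_i)$. The Vitali--Besicovitch theorem then gives the family.

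\begin{lemma}\label{squeeze}
Let $\nu_1,\dots,\nu_N$ be finite rectifiable measures in $\Om$, of dimensions $n-k_l$ with $k_l\ge1$, and with unit tangent multivectors $\zeta_l$. For every $\delta>0$ there is a bi-Lipschitz homeomorphism $\phi$ of $\Om$, equal to the identity outside a compact set, such that
\[
|\phi-\id|\le\delta,\qquad|\nabla\phi|\le C,\qquad|(\nabla\phi)^{-1}|^q\det\nabla\phi\le C\quad\text{for }1\le q\le\min_lk_l .
\]
Moreover there are $\omega_\alpha\in C(\overline\Om)$ with $\omega_\alpha\ge|\Lambda^{|\bar\alpha|}\nabla\phi\;e_{\bar\alpha}|$ a.e.\ and
\begin{equation}\label{flat}
\sum_l\sum_{|\alpha|=k_l}\int\omega_\alpha\,|\langle\zeta_l,e_{\bar\alpha}\rangle|\,d\nu_l\le\sum_l\nu_l(\Om)+\delta .
\end{equation}
\end{lemma}
\begin{proof}
Apply \eqref{cover} to $\lambda=\sum\nu_l$, with $f$ the orthogonal projection onto the tangent plane. In $B_i$ use coordinates $(x',x'')\in H\times H^\perp$ centred at $z_i$, where $H$ is the plane of $D_i$. Let $k=\dim H^\perp$. Set
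\[
\phi(x',x'')=(x',\tau(x)\,x''),\qquad \tau(x)=\max\Big\{\eta,\min\Big\{1,\frac{\dist(x,D_i)}{\eta r_i}\Big\}\Big\},
\]
and $\phi=\id$ outside the balls.

The map is increasing along the rays normal to $H$, so it is a homeomorphism. We have $|x''||\nabla\tau|\le\tau$, and $\nabla_{x''}\tau$ is a nonnegative multiple of $x''$. So the normal block of $\nabla\phi$ is symmetric with eigenvalues in $[\tau,2\tau]$. Therefore $|\nabla\phi|\le C$, $|(\nabla\phi)^{-1}|\le C/\tau$ and $\det\nabla\phi\le C\tau^k$, which gives the stated bounds.

On $O_i$ we have $\nabla\phi=P_H+\eta P_{H^\perp}$. Choose $\omega_\alpha\le C$ continuous, and equal to the constant $|\Lambda^{|\bar\alpha|}\nabla\phi\,e_{\bar\alpha}|$ on a compact subset of $O_i$ of almost full $\lambda$-measure. For $|\alpha|=k$ this constant is at most $|\langle\vec H,e_{\bar\alpha}\rangle|+C\eta$. By \eqref{cover}, outside a set of small measure $\nu_l$ lives in those $O_i$ for which $k=k_l$. There
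\[
\sum_\alpha|\langle\vec H,e_{\bar\alpha}\rangle|\,|\langle\zeta_l,e_{\bar\alpha}\rangle|\le1
\]
by the Cauchy--Schwarz inequality. Taking $\eta$ small gives \eqref{flat}.
\end{proof}

\begin{lemma}\label{lusin}
Let $\lambda$ be a finite measure on $U$, with $\lambda\res E$ $n$-rectifiable. Let $\Xi$ be a bounded Borel field of linear maps $\R^{n+m}\to\R^m$. Assume that $\Xi=0$ outside $E$, and that $\Xi(z)$ annihilates the tangent plane at $\lambda$-a.e.\ $z\in E$. Then there are $\Gamma_i\in C^1_c(U;\R^m)$, with uniformly bounded gradients, such that $\Gamma_i\to0$ uniformly and $\nabla\Gamma_i\to\Xi$ in $\lambda$-measure.
\end{lemma}
\begin{proof}
Apply \eqref{cover} with $f=\Xi$, and put $\Gamma(z)=\sum_i\chi_i(z)\,\Xi(z_i)(z-z_i)$. Here $\chi_i=1$ on $O_i$, $\chi_i$ is supported within distance $\eta r_i$ of $D_i$, and $|\nabla\chi_i|\le C/(\eta r_i)$. Since $|\Xi(z_i)(z-z_i)|\le\|\Xi\|_\infty\dist(z,D_i)$, we have $|\Gamma|\le\eta\|\Xi\|_\infty$ and $|\nabla\Gamma|\le C\|\Xi\|_\infty$. Also $\nabla\Gamma=\Xi(z_i)$ on $O_i$. Let $\eta\to0$.
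\end{proof}

\section{Construction and main properties of approximating sequences}\label{sec4}

\subsection{From the skeleton to the whole domain}

\begin{prop}\label{stair}
Let $T\in\cart$ have underlying map $u$.
\begin{itemize}
\item[(a)] Let $K_i$ be good grids. Let $w_{i,j}:K_i^2\to Q$ be Lipschitz maps with $(w_{i,j})_\sharp\cur F\wto Y_F$ as $j\to\infty$, whenever $\dim F\le2$. Assume that for $|\alpha|=|\beta|=k\in\{1,2\}$
\[
b^\beta_\alpha:=\limsup_i\limsup_j\;h_i^{n-k}\sum_{F\parallel\alpha}\Vol^\beta(w_{i,j},F)<\infty .
\]
Then $T$ has an approximation which is sharp at all orders $k\ge3$ and satisfies $\mu^\beta_\alpha(U)\le b^\beta_\alpha$ at orders $1$ and $2$.
\item[(b)] Let $2\le p<\min\{n,m\}$ and $u\in W^{1,p}$, and let $T-G_u$ have order greater than $p$. Then $T$ has a $p$-controlled approximation which is sharp at all orders greater than $p$.
\end{itemize}
\end{prop}
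\begin{proof}
In case (a) put $\ell=0$ and $s=2$. In case (b) put $\ell=s=\lfloor p\rfloor$, and let $w_{i,j}$ be the restrictions to $K_i^s$ of a rapidly converging sequence of mollifications of $u$. For a.e.\ $a$ they converge to $u$ in $W^{1,p}(F)$ on every face with $\dim F\le s$. Their graphs then converge to $G_{u|_F}$, with bounded area, because $p\ge\dim F$. Moreover $T_F=G_{u|_F}$ on these faces, because $T-G_u$ has order greater than $p$. So in both cases the data converge on $K_i^s$. We fix $i$ and drop it from the notation.

\emph{Step 1: Extension.} Let $k>s$. Suppose that the $w_j$ are defined on $K^{k-1}$, and that $(w_j)_\sharp\cur F\wto Y_F$ with bounded masses on all its faces. Let $F$ be a $k$-face. The cycles $(w_j)_\sharp\cur{\partial F}-\partial Y_F$ have bounded masses and supports, and they tend to zero weakly. By \cite[4.2.17]{Fe} they tend to zero in the flat norm, so they bound integral currents $Z_j$ with $\M(Z_j)\to0$. Apply Lemma \ref{white} to $Y_F+Z_j$. By induction we extend $w_j$ to $K$, with values in a fixed cube, so that
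\begin{equation}\label{high}
(w_j)_\sharp\cur F\wto Y_F,\qquad\limsup_j\Vol^\beta(w_j,F)\le|(T_F)^\beta_\alpha|(U)
\end{equation}
for all $F\parallel\alpha$ with $|\alpha|>s$.

\emph{Step 2: Concentration.} Write $w=w_j$ and put $v=w\circ R_\eps$, where $R_\eps$ is built on the lattice of $K$. Let $|\alpha|=|\beta|=k$, with $k>\ell$ or $k=\ell=0$. By (R1), the minor $M^\beta_\alpha(\nabla v)$ vanishes unless $s_i<\eps$ for all $i\in\alpha$, and it is $O(\eps^{-k})$. The region where some further $s_i$ is also less than $\eps$ has measure $O(\eps^{k+1})$. In the remaining region, $v$ is a rescaling of $w|_F$ for a face $F\parallel\alpha$, and it does not depend on $x_{\bar\alpha}$. Hence, as $\eps\to0$,
\begin{align*}
(G_v)^\beta_\alpha&\wto\sum_{F\parallel\alpha}(\mathcal H^{n-k}\res F^*)\otimes(w_\sharp\cur F)^\beta,\\
\limsup_{\eps\to0}\int|M^\beta_\alpha(\nabla v)|\,dx&\le h^{n-k}\sum_{F\parallel\alpha}\Vol^\beta(w,F).
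\end{align*}
Here $F^*$ is the part in $K$ of the $(n-k)$-cube of side $h$ that is orthogonal to $F$ and has the same centre.

Let $j\to\infty$. Then $(w_\sharp\cur F)^\beta$ tends to $Y_F^\beta$, which is the $y$-marginal of $(T_F)^\beta_\alpha$. Away from $\partial\Om$, the resulting measure is obtained from the first sum in \eqref{good} by moving mass a distance at most $Ch$. So it tends to $T^\beta_\alpha$ as $i\to\infty$. By \eqref{high} and \eqref{good}, a diagonal sequence is sharp at the orders greater than $s$. This proves (a).

\emph{Step 3: The Sobolev estimate.} In case (b), the set $\{s_*<\eps\}$ contributes $O(\eps^{\ell+1-p})$ to $\int(1+|\nabla v|^p)$. On its complement, $R_\eps$ maps onto faces $F\parallel\alpha$ of dimension $\ell$, and $x_\alpha-c_\alpha=s_*(R_\eps(x)_\alpha-c_\alpha)$. Use $R_\eps(x)_\alpha$ and $s_*$ as integration variables. Since $\int_0^1t^{\ell-p}\,dt<\infty$, we get for every $\varphi\ge0$ in $C_b(U)$
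\[
\int_{\{s_*>\eps\}}\varphi(R_\eps(x),v)(1+|\nabla v|^p)\,dx\le Ch^{n-\ell}\int_{K^\ell}\varphi(x,w)(1+|\nabla w|^p)\,d\mathcal H^\ell .
\]
Let $\eps\to0$, then $j\to\infty$, then $i\to\infty$. By \eqref{riemann}, the grids can be chosen so that along the diagonal sequence
\[
\lim\,(\id\times v)_\sharp\big((1+|\nabla v|^p)\mathcal L^n\big)\le C\,(\id\times u)_\sharp\big((1+|\nabla u|^p)\mathcal L^n\big).
\]
So $v\to u$ in measure, the sequence is $p$-controlled, and its area is bounded.

Let $G_u+S'$ be a limit of the graphs. Its components of order at most $p$ are absolutely continuous with respect to $T_{(0)}$, while $\|S'\|$ is singular. So these components are those of $G_u$, and hence those of $T$. The other components are those of $T$ by Step 2.
\end{proof}

\subsection{Flattening the level sets}
In the rest of this section $(v_j)$ is an approximation of $T$, in one of the following three situations.
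\begin{itemize}
\item[(A)] It is sharp at all orders. We let $I$ be the set of all positive orders, and $\ell=0$.
\item[(B)] It is sharp at order one. We let $I=\{1\}$ and $\ell=0$.
\item[(C)] The map $u$ and the approximation are as in Proposition \ref{stair}(b). We let $I$ be the set of orders greater than $p$, and $\ell=\lfloor p\rfloor$.
\end{itemize}

\begin{prop}\label{horizontal}
There is another approximation $(\tilde v_j)$ of $T$ such that
\begin{equation}\label{mixed}
|(G_{\tilde v_j})^\beta|(U)\to|T^\beta|(U)\qquad\text{whenever }|\beta|\in I .
\end{equation}
It satisfies $\tilde\mu(U)\le C\mu(U)$, and in case (C) it is $p$-controlled.
\end{prop}
\begin{proof}
We take $\tilde v_j=R_\eps\circ v_j\circ\phi^{-1}$, where $R_\eps$ is now built on a lattice $\delta(b+\mathbb Z^m)$ of the target. The parameter $\eps$ runs through a sequence tending to zero. For small $\delta$ we choose first $b$, then $\phi$, then $\eps$, and finally $j$.

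\emph{Step 1: Level sets.} Let $|\beta|=k\in I$. Slice $T$ by $y_\beta=t\in\R^k$ and project the slice onto $\Om$, counting multiplicities without sign. For a.e.\ $t$ this gives an $(n-k)$-rectifiable measure $\nu^\beta_t$, with unit tangent multivector $\zeta^\beta_t$. By the coarea and area formulas,
\begin{equation}\label{coarea}
\int f(x,y_\beta)\,d|T^\beta_\alpha|=\int_{\R^k}\int_\Om f(x,t)\,|\langle\zeta^\beta_t,e_{\bar\alpha}\rangle|\,d\nu^\beta_t\,dt
\end{equation}
for bounded Borel $f$, and $\int\nu^\beta_t(\Om)\,dt=|T^\beta|(U)$.

\emph{Step 2: Choice of the lattice.} Let $\mathcal C^\beta=\delta(b_\beta+(\frac12,\dots,\frac12)+\mathbb Z^k)$ be the set of cell centres in $\R^k$. For a.e.\ $b$ the following two facts hold.
\begin{itemize}
\item The set where $R_\eps$ is not smooth is null for $\mu$ and for all the measures $(\id\times v_j)_\sharp\mathcal L^n$.
\item Every point of $\mathcal C^\beta$ is a Lebesgue point of $t\mapsto\int\omega|\langle\zeta^\beta_t,e_{\bar\alpha}\rangle|\,d\nu^\beta_t$, for all $\omega\in C(\overline\Om)$. It suffices to check this on a countable dense set of $\omega$.
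\end{itemize}
By \eqref{riemann}, (R2), Fatou's lemma and Markov's inequality, we can choose $b$ so that in addition
\begin{equation}\label{choice}
\delta^k\sum_{t\in\mathcal C^\beta}\nu^\beta_t(\Om)\le|T^\beta|(U)+o(1),\qquad\liminf_{\eps\to0}\int W_\eps(y)\,d\mu\le C\mu(U),
\end{equation}
where $o(1)\to0$ as $\delta\to0$. In case (C) we fix $q>1$ with $pq<\ell+1$, and we also require $\int s_*^{-pq}(y)\,d\sigma\le C\sigma(U)$.

Since $T$ has bounded support, only finitely many of the measures $\delta^{|\beta|}\nu^\beta_t$, with $t\in\mathcal C^\beta$ and $|\beta|\in I$, are nonzero. Let $\phi$ and $\omega_\alpha$ be given by Lemma \ref{squeeze} for this family.

\emph{Step 3: Estimates.} The graph of $\tilde v_j$ is the image of the graph of $v_j$ under $\phi\times R_\eps$. For $|\beta|\in I$, (R1) and the triangle inequality give
\[
|(G_{\tilde v_j})^\beta|(U)\le\sum_\alpha\int\omega_\alpha(x)J^\beta_\eps(y)\,d|(G_{v_j})^\beta_\alpha| .
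\]
By sharpness, the right-hand side tends to $\sum_\alpha\int\omega_\alpha J^\beta_\eps\,d|T^\beta_\alpha|$ as $j\to\infty$. The function $J^\beta_\eps$ equals $\eps^{-k}$ on the cubes of side $\eps\delta$ centred at $\mathcal C^\beta$, and it vanishes elsewhere. So, by \eqref{coarea}, as $\eps\to0$ this quantity tends to
\[
\delta^k\sum_{t\in\mathcal C^\beta}\sum_\alpha\int\omega_\alpha|\langle\zeta^\beta_t,e_{\bar\alpha}\rangle|\,d\nu^\beta_t .
\]
By \eqref{flat} and \eqref{choice}, the sum of these numbers over $|\beta|\in I$ is at most $\sum_{|\beta|\in I}|T^\beta|(U)+o(1)$.

The area of $\tilde v_j$ is at most $C\int W_\eps(v_j)|\mathcal M(\nabla v_j)|\,dx$. By \eqref{choice}, its limit in $j$ is at most $C\mu(U)$ along a sequence $\eps\to0$. Now join $\id$ to $\id\times R_\eps$, and then to $\phi\times R_\eps$, by linear homotopies. They move points by at most $C\delta$. The minors of $(1-t)\id+t\nabla R_\eps$ are bounded by $CW_\eps$. Hence $G_{\tilde v_j}-G_{v_j}$ bounds locally a current whose mass is at most $C\delta\mu(U)$ in the limit.

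A diagonal sequence with $\delta\to0$ is therefore an approximation of $T$. It satisfies \eqref{mixed}, by the upper bound above and lower semicontinuity.

In case (C) all the $k_l$ exceed $p$. So Lemma \ref{squeeze} and (R2) give
\[
|\nabla\tilde v_j|^p\circ\phi\;\det\nabla\phi\le C\max\{\eps,s_*(v_j)\}^{-p}\,|\nabla v_j|^p .
\]
The limit in $j$ of the new $p$-energy measure is thus dominated by the image of $Cs_*^{-p}\sigma$ under a map that is $C\delta$-close to the identity. The densities $s_*^{-p}$ are bounded in $L^q(\sigma)$, uniformly in $\delta$. Hence the limit as $\delta\to0$ is finite and absolutely continuous with respect to $\sigma$.
\end{proof}

\subsection{Projecting inside the fibres}

\begin{prop}\label{vertical}
There is an approximation $(\hat v_j)$ of $T$ with the following properties.
\begin{itemize}
\item In cases (A) and (C), $\limsup_j\mathbb A(\hat v_j,\Om_j)\le\M(T)$.
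\item In case (B), $\limsup_j\int|\nabla\hat v_j|\le|T_{(1)}|(U)$ and $\limsup_j\mathbb A(\hat v_j,\Om_j)\le C\mu(U)$.
\item In case (C), also $\limsup_j\int|\nabla\hat v_j|^p\le\int_\Om|\nabla u|^p$.
\end{itemize}
\end{prop}
\begin{proof}
We replace $(v_j)$ by the approximation of Proposition \ref{horizontal} and keep the notation. Put $I_0=I\cup\{0\}$, and $\mu_k=\sum_{|\beta|=k}\sum_\alpha\mu^\beta_\alpha$. Put $\lambda=\mu+\sigma$ in case (C), and $\lambda=\mu$ otherwise. By \eqref{mixed}, $\lambda\ll\|T\|$ in cases (A) and (C).

\emph{Step 1: An algebraic identity.} At a point of order $k$, with tangent plane \eqref{plane}, define
\[
\Pi(x,y):=(x,Ax+P_Vy).
\]
This map is the identity on the tangent plane, and $\Lambda^n\Pi$ annihilates all components of order greater than $k$. For a suitable $c>0$ we have $\vec T=c\,\Lambda^{n-k}(\id,A)\vec H\wedge\vec V$. So $\vec T^\beta=c\langle\vec V,\varepsilon_\beta\rangle\vec H$ when $|\beta|=k$, and therefore
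\begin{equation}\label{identity}
\Lambda^n\Pi\,(\vec T^\beta\wedge\varepsilon_\beta)=\langle\vec V,\varepsilon_\beta\rangle^2\,\vec T,\qquad\sum_{|\beta|=k}\langle\vec V,\varepsilon_\beta\rangle^2=1 .
\end{equation}

\emph{Step 2: The transformation.} Fix $L>0$. Let $E$ be the set of points of $T$ with order in $I_0$ and $|A|\le L$. Removing a $\|T\|$-null set, we may assume that $\lambda\res E\ll\|T\|$. Apply Lemma \ref{lusin} with
\[
\Xi(x,y)=Ax+P_Vy-y\quad\text{on }E,
\]
and $\Xi=0$ elsewhere. Put $\Theta_i(x,y)=(x,y+\Gamma_i(x,y))$ and $\hat v_{i,j}=v_j+\Gamma_i(\cdot,v_j)$. Then $G_{\hat v_{i,j}}=(\Theta_i)_\sharp G_{v_j}$. By the homotopy formula, these currents tend to $T$ when first $j\to\infty$ and then $i\to\infty$. Moreover $\nabla\Theta_i$ converges, boundedly and in $\lambda$-measure, to $\Pi$ on $E$ and to the identity outside $E$.

\emph{Step 3: The area.} Let $\psi(\xi)$ stand for either $|\xi|$ or $|\xi_{(1)}|$. Split $\mathcal M(\nabla v_j)$ according to $\beta$ and use the triangle inequality. For $|\beta|\in I_0$ we may apply Reshetnyak's theorem, thanks to \eqref{mixed}. This gives
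\begin{align*}
\limsup_j\int\psi(\mathcal M(\nabla\hat v_{i,j}))\,dx\le{}&\sum_{|\beta|\in I_0}\int\psi\big(\Lambda^n\nabla\Theta_i(\vec T^\beta\wedge\varepsilon_\beta)\big)\,d\|T\|\\
&+\sum_{k\notin I_0}\int\sup_{\xi=\xi_{(k)},\,|\xi|\le1}\psi(\Lambda^n\nabla\Theta_i\,\xi)\,d\mu_k .
\end{align*}
Let $i\to\infty$. On $E$, the first sum tends to $\int_E\psi(\vec T)\,d\|T\|$ by \eqref{identity}.

On $E$ the second sum tends to zero. Indeed, at a point of order $k_0$ the orders $k>k_0$ are annihilated by $\Lambda^n\Pi$. An order $k<k_0$ with $k\notin I_0$ occurs only in case (C), with $k\le p<k_0$. Then $\mu_k\ll T_{(0)}$, so $\mu_k$ does not charge such points.

Outside $E$ the transformation is the identity in the limit. We obtain
\begin{align*}
\limsup_i\limsup_j\mathbb A(\hat v_{i,j},\Om_j)&\le\M(T)+C\mu(U\setminus E),\\
\limsup_i\limsup_j\int|\nabla\hat v_{i,j}|\,dx&\le|T_{(1)}|(U)+C|T_{(1)}|(U\setminus E)\qquad\text{in case (B)}.
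\end{align*}
In cases (A) and (C), $\|T\|$-a.e.\ point has order in $I_0$. Hence $\lambda(U\setminus E)\to0$ as $L\to\infty$. In case (B), $T_{(1)}$ is carried by the points of order $0$ and $1$. Hence $|T_{(1)}|(U\setminus E)\to0$.

\emph{Step 4: The Sobolev norm.} In case (C) we have
\[
|\nabla\hat v_{i,j}|\le|\nabla_x\Gamma_i|+|\id+\nabla_y\Gamma_i|\,|\nabla v_j|,
\]
where the operator norm is used for the matrix multiplying $\nabla v_j$. The measures $T_{(0)}$ and $\sigma$ are carried by the points of order zero. At those points of $E$, $\nabla_x\Gamma_i\to\nabla u$ and $\id+\nabla_y\Gamma_i\to0$ in $\lambda$-measure. By Minkowski's inequality,
\[
\limsup_i\limsup_j\|\nabla\hat v_{i,j}\|_{L^p}\le\|\nabla u\|_{L^p}+\sigma(U\setminus E)^{1/p}.
\]
A diagonal sequence with $L\to\infty$ has all the stated properties.
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{sec5}

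\begin{proof}[Proof of Theorem \ref{T1}]
Let $u_j\to T$ with bounded area. By Lemma \ref{inherit}(a), for every $h$ and a.e.\ $a$ the restrictions to $K^2$ are admissible for $\mathcal A_2(T,K)$. By Fubini's theorem,
\[
\int_{[0,1]^n}\sum_{k=1}^2h^{n-k}\sum_{\dim F=k}\mathbb A(u_j,F)\,da\le C\mathbb A(u_j,\Om).
\]
Fatou's lemma gives $\mathcal A_2(T)\le C\mathcal A^{L^1}(T)$. We also have $\M(T)\le\mathcal A^{L^1}(T)$. Lemma \ref{inherit}(b) gives the necessity in (ii).

Conversely, let $\mathcal A_2(T)<\infty$. Choose $h_i\to0$ and measurable majorants of $a\mapsto\mathcal A_2(T,K(h_i,a))$ whose integrals tend to $\mathcal A_2(T)$. By Fatou's lemma there are $a$ and a subsequence for which the grids $K_i$ are good and $\limsup_i\mathcal A_2(T,K_i)\le\mathcal A_2(T)$. Apply Proposition \ref{stair}(a) to optimal sequences on $K_i^2$. We obtain an approximation with $\mu(U)\le C(\M(T)+\mathcal A_2(T))$. Lemma \ref{smooth} then gives (i).

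Finally assume the condition in (ii), and take good grids on which it holds. An optimal sequence on $K_i^2$ has area converging to $\M(T_F)$ on every face of dimension $1$ or $2$. By Reshetnyak's theorem, $\Vol^\beta(w_{i,j},F)\to|(T_F)^\beta_\alpha|(U)$. So \eqref{good} gives $b^\beta_\alpha\le|T^\beta_\alpha|(U)$, and the approximation of Proposition \ref{stair}(a) is sharp at all orders. We conclude by Proposition \ref{vertical}, case (A), and Lemma \ref{smooth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The lower bounds in (i) and (iii), and the necessity in (ii), follow from Lemma \ref{inherit} and Fatou's lemma. For the converse statements, assume that $\int\mathcal A(T_P)\,dP<\infty$.

\emph{Step 1: Planar recovery sequences.} Each section $P\cap\Om$ is convex. By Lemma \ref{smooth}, a recovery sequence $u^P_j$ for $\mathcal A(T_P)$ can be chosen among the polynomials with rational coefficients that map $P\cap\Om$ into $Q$. The area, the strict distance and a metric for weak convergence are measurable in $P$. So $\mathcal A(T_P)$ is measurable. Taking the first polynomial that is optimal within $1/j$ makes $P\mapsto u^P_j$ measurable as well.

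Apply Lemma \ref{inherit} inside each plane. It applies to every subsequence, so its conclusions hold in measure with respect to the position of lines and faces. By Fubini's theorem they hold in measure jointly with $P$. After extracting a subsequence in $j$, they hold for a.e.\ $a$ in every plane of the grids $K(h_i,a)$. We choose these grids good, and such that the Riemann sums of $\mathcal A(T_P)$ converge.

\emph{Step 2: Gluing.} On each edge $F$ of such a plane, $u^P_j$ converges strictly to $u|_F$. We use \cite[Proposition 3.6]{Sc}. It states that, after reparametrization by the arc length of their graphs (measured by $|\dot u_j^P|+1$), strictly converging curves have bounded Lipschitz constants and converge uniformly, together with the changes of parameter. The limit $\gamma_F$ depends only on $u|_F$. It runs through the values of $u$ and crosses each jump along a segment.

To each $2$-face we attach two collars. The first carries the homotopy of reparametrizations, and it has zero area in $\R^m$. The second carries the linear interpolation to the curves $\gamma_F$, and its area tends to zero. We then map the enlarged face back to the original one by a bi-Lipschitz change of variables. The resulting maps agree along the edges, so they define Lipschitz maps $w_{i,j}:K_i^2\to Q$. On the edges $w_{i,j}=\gamma_F$. On the $2$-faces,
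\[
(w_{i,j})_\sharp\cur F\wto Y_F,\qquad\Vol^\beta(w_{i,j},F)=\Vol^\beta(u^P_j,F)+o(1).
\]

The same convergence shows that the slice of $T$ over a.e.\ coordinate line is the graph of $u$ completed by segments. By \eqref{slice} and \cite[Theorem 3.108]{AFP},
\begin{equation}\label{first}
T_{(1)}=\int_0^1(\id\times u^\theta)_\sharp Du\;d\theta .
\end{equation}
Here $u^\theta=\theta u^++(1-\theta)u^-$ on the jump set, and $u^\theta$ is the precise representative elsewhere. In particular $|T_{(1)}|(U)=|Du|(\Om)$, and on the edges $\Vol^\beta(\gamma_F,F)=|(T_F)^\beta_\alpha|(U)$.

\emph{Step 3: Conclusion.} Proposition \ref{stair}(a) gives an approximation which is sharp at order one and satisfies $\mu(U)\le C(\M(T)+\int\mathcal A(T_P)\,dP)$. Proposition \ref{vertical}, case (B), and Lemma \ref{smooth} make it smooth and strictly convergent. This proves (i).

Under the condition in (ii), Lemma \ref{inherit}(b) and Reshetnyak's theorem show that the approximation is sharp at order two as well. Case (A) then gives convergence of the areas to $\M(T)$. By Reshetnyak's theorem $\int|\nabla u_j|\to|T_{(1)}|(U)=|Du|(\Om)$, so the convergence is strict.

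In (iii) no current is given, and we start from recovery sequences for $\mathcal A(u|_P,P\cap\Om)$. We glue them as in Step 2. Since $m=2$, there are no minors of order three or more. So we may replace Step 1 of Proposition \ref{stair} by arbitrary Lipschitz extensions. Step 2 of that proof then gives maps converging to $u$, with area at most $C\int\mathcal A(u|_P,P\cap\Om)\,dP$ in the limit. Their components of order one converge to the right-hand side of \eqref{first}, each with convergence of the total variation. By the closure theorem, a subsequence is an approximation of some $T\in\cart$, and it is sharp at order one. We conclude by case (B), as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $p\ge\min\{n,m\}$, then $\mathscr S_p(u)=\{0\}$ and the first assertion follows by mollification. Let $p<\min\{n,m\}$ and $T=G_u+S$.

Let $\pi_L$ be the projection of $\R^m$ onto the ball of radius $L$. Then
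\[
T^L:=(\id\times\pi_L)_\sharp T=G_{\pi_L\circ u}+S^L
\]
belongs to $\cart$. The current $S^L$ has order greater than $p$, since a map acting in the fibres cannot increase the rank of the horizontal projection. As $L\to\infty$, $\M(T^L-T)\to0$ and $\pi_L\circ u\to u$ in $W^{1,p}$. So we may assume that $T\in\cart$.

Proposition \ref{stair}(b), Proposition \ref{vertical} in case (C), and Lemma \ref{smooth} give smooth maps $u_j\to T$ with $\mathbb A(u_j,\Om)\to\M(T)$ and $\limsup\|\nabla u_j\|_{L^p}\le\|\nabla u\|_{L^p}$. By uniform convexity $u_j\to u$ in $W^{1,p}$. This proves the first assertion.

The function $g$ is Lipschitz. Its positively $1$-homogeneous extension $\bar g$ is therefore convex and continuous on the half-space $\{\xi_{(0)}\ge0\}$, and it equals $g^\infty$ on $\{\xi_{(0)}=0\}$. By Reshetnyak's theorem, the energies of the $u_j$ converge to
\[
\int\bar g(\vec T)\,d\|T\|=\int_\Om g(\mathcal M(\nabla u))\,dx+\int g^\infty(\vec S)\,d\|S\| .
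\]

Conversely, let $(u_j)$ have bounded energy. Assume that it converges to $u$ strongly in $W^{1,p}$, or weakly if $p$ is not an integer. The minors of order at most $p$ are equi-integrable, and the others are bounded in $L^1$ by \eqref{growth}. A subsequence of the graphs converges to a cycle $G_u+S$. Its components of order at most $p$ are absolutely continuous with respect to $(\id\times u)_\sharp\mathcal L^n$, by equi-integrability. Hence $S\in\mathscr S_p(u)$. Reshetnyak's lower semicontinuity theorem \cite[Theorem 2.38]{AFP} gives $\int\bar g(\vec T)\,d\|T\|\le\liminf_j\int g(\mathcal M(\nabla u_j))\,dx$ for $T=G_u+S$. Applied to an optimal sequence, this proves \eqref{formula} and the existence of the minimum.
\end{proof}

\section{Examples of representation formulas}\label{sec6}

\subsection{The total variation of the Jacobian}
If $p\ge m-1$, then $\mathscr S_p(u)$ has at most one element. Indeed, the difference $Z$ of two elements is a cycle all of whose components have order $m$. The identity $\partial Z=0$ says that these components have zero derivatives in $y$, and then $Z=0$ because its mass is finite. Hence \eqref{formula} is an integral representation when $p\ge\max\{2,m-1\}$.

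Let $m=n$ and $n-1<p<n$. Following \cite{FFM}, set
\[
TV(u,\Om):=\inf\Big\{\liminf_j\int_\Om|\det\nabla u_j|\,dx:\ u_j\text{ smooth},\ u_j\wto u\text{ in }W^{1,p}\Big\}.
\]
For a.e.\ $a$, the map $u$ is continuous on the boundary of each cube $F$ of $K(h,a)$. So the degree $\deg(u,F,y)$ is defined for a.e.\ $y$.

\begin{cor}
Let $n\ge3$, $n-1<p<n$, and let $u\in W^{1,p}(\Om;\R^n)$ be bounded. Then
\[
TV(u,\Om)=\lim_{h\to0}\int_{[0,1]^n}\sum_{\substack{F\in K(h,a)\\ \dim F=n}}\int_{\R^n}|\deg(u,F,y)|\,dy\,da .
\]
This is finite exactly when $\mathscr S_p(u)$ has an element $S$, and then $TV(u,\Om)=\int_\Om|\det\nabla u|\,dx+\M(S)$.
\end{cor}
\begin{proof}
The last sentence is Theorem \ref{T3} for $g=|\det|$. If $S$ exists, then $T=G_u+S$ has bounded support, by uniqueness and truncation. The current $Y_F$ is top-dimensional with boundary $u_\sharp\cur{\partial F}$, so its density is $\deg(u,F,\cdot)$. Hence each sum of degrees is at most $|T_{(n)}|(U)=TV(u,\Om)$.

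Conversely, define $Y_F$ to be the current with density $\deg(u,F,\cdot)$. Choose good grids on which the sums do not exceed, in the limit, the lower limit of their averages. Run the construction of Proposition \ref{stair}(b) with these $Y_F$; its estimates use no other information on $T$. It gives maps converging weakly to $u$ in $W^{1,p}$ whose Jacobians have, in the limit, $L^1$ norm at most that lower limit. The argument of Lemma \ref{smooth} makes them smooth on $\overline\Om$.
\end{proof}

\subsection{Sharpness of the exponent}
Let $u_\varphi(x)=\varphi(x/|x|)$ on a disc $B\subset\R^2$, where $\varphi$ is the double eight curve. Then $\partial G_{u_\varphi}=0$, and $\mathcal A^{L^1}(u_\varphi,B)>\M(G_{u_\varphi})$ by \cite[Theorem 6.1]{Sc}. On $\Om=B\times(0,1)^{n-2}$ put $u(x)=u_\varphi(x_1,x_2)$. For every $p<2$ we have $u\in W^{1,p}$ and $0\in\mathscr S_p(u)$.

If \eqref{formula} held for the area, $G_u$ would be a limit in mass of smooth graphs. By Lemma \ref{inherit}(b) the same would be true of $G_{u_\varphi}$, which is impossible. Thus Theorem \ref{T3} fails for all $p<2$, in every dimension. By Theorem \ref{T1}, every failure of approximation in area is already visible on $2$-skeleta, as it is in this example.

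\begin{thebibliography}{99}
\bibitem{ADM} E. Acerbi, G. Dal Maso, New lower semicontinuity results for polyconvex integrals, Calc. Var. PDE 2 (1994), 329--371.
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford, 2000.
\bibitem{BCS} G. Bellettini, S. Carano, R. Scala, The relaxed area of $\mathbb S^1$-valued singular maps in the strict $BV$-convergence, ESAIM Control Optim. Calc. Var. 28 (2022).
\bibitem{BCS2} G. Bellettini, S. Carano, R. Scala, Relaxed area of graphs of piecewise Lipschitz maps in the strict $BV$-convergence, arXiv:2305.11299.
\bibitem{BES} G. Bellettini, A. Elshorbagy, R. Scala, The $L^1$-relaxed area of the graph of the vortex map, arXiv:2107.07236.
\bibitem{Be} F. Bethuel, The approximation problem for Sobolev maps between two manifolds, Acta Math. 167 (1991), 153--206.
\bibitem{BFM} G. Bouchitt\'e, I. Fonseca, J. Mal\'y, The effective bulk energy of the relaxed energy of multiple integrals below the growth exponent, Proc. Roy. Soc. Edinburgh A 128 (1998), 463--479.
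\bibitem{CM} S. Carano, D. Mucci, Strict $BV$ relaxed area of Sobolev maps into the circle: the high dimension case, arXiv:2311.18777.
\bibitem{DG} E. De Giorgi, On the relaxation of functionals defined on cartesian manifolds, in \emph{Developments in Partial Differential Equations and Applications to Mathematical Physics}, Plenum, 1992.
\bibitem{DP} G. De Philippis, Weak notions of Jacobian determinant and relaxation, ESAIM Control Optim. Calc. Var. 18 (2012), 181--207.
\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{FFM} I. Fonseca, N. Fusco, P. Marcellini, On the total variation of the Jacobian, J. Funct. Anal. 207 (2004), 1--32.
\bibitem{GMS93} M. Giaquinta, G. Modica, J. Sou\v cek, Graphs of finite mass which cannot be approximated in area by smooth graphs, Manuscripta Math. 78 (1993), 259--271.
\bibitem{GMS} M. Giaquinta, G. Modica, J. Sou\v cek, \emph{Cartesian Currents in the Calculus of Variations I, II}, Springer, 1998.
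\bibitem{HL} F. Hang, F. Lin, Topology of Sobolev mappings II, Acta Math. 191 (2003), 55--107.
\bibitem{Ma} J. Mal\'y, $L^p$-approximation of Jacobians, Comment. Math. Univ. Carolin. 32 (1991), 659--666.
\bibitem{Mar} P. Marcellini, On the definition and the lower semicontinuity of certain quasiconvex integrals, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986), 391--409.
\bibitem{Mu98} D. Mucci, Graphs of finite mass which cannot be approximated by smooth graphs with equibounded area, J. Funct. Anal. 152 (1998), 467--480.
\bibitem{Mu01} D. Mucci, A characterization of graphs which can be approximated in area by smooth graphs, J. Eur. Math. Soc. 3 (2001), 1--38.
\bibitem{MS} D. Mucci, R. Scala, Explicit formulas of strict $BV$ relaxed energies for polyconvex functionals with linear growth, arXiv:2608.03821.
\bibitem{Pa} E. Paolini, On the relaxed total variation of singular maps, Manuscripta Math. 111 (2003), 499--512.
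\bibitem{Sc} R. Scala, On the relaxation of polyconvex functionals with linear growth under strict convergence in $BV$, arXiv:2508.11041.
\bibitem{Wh} B. White, Existence of least-area mappings of $N$-dimensional domains, Ann. of Math. 118 (1983), 179--185.
\end{thebibliography}

\end{document}
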